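\documentclass{article}

\usepackage{times}
\usepackage[left=3cm,top=2cm,right=3cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\tX}{\tilde X}
\newcommand{\tY}{\tilde Y}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fL}{\mathfrak L}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\vdim}{\operatorname{vdim}}
\newcommand{\Aut}{\operatorname{Aut}}
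\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sA}{\mathsf A}
\newcommand{\tA}{\tilde{\mathsf A}}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\epsilon}

\title{Virtual classes of blow-ups in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\tX$ be the blow-up of a projective manifold $X$ along a submanifold $Z$ of codimension $r$ with normal bundle $N$. In every genus, we prove that the virtual class of stable maps to $\tX$ pushes forward to that of $X$, away from the maps having a subcurve $C'$ in $Z$, attached at $k$ nodes, with $\chi(C',N)+k\le 0$. The bound is optimal: a subcurve of genus $h$ with $\chi(C',N)+k=0$ contributes with multiplicity $-(1-r)^h$. Both statements follow from a blow-up formula in the Chow group, which holds with no hypothesis on $N$.
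\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold, and let $\pi:\tX\to X$ be its blow-up along a connected submanifold $\iota:Z\hookrightarrow X$ of codimension $r\ge2$. Write $N$ for the normal bundle, $E=\bP(N)$ for the exceptional divisor, and $e$ for the class of a line in a fibre of $E$. Each class in $H_2(\tX)$ has the form $\pi^!\beta-me$, where $\beta\in H_2(X)$ is its image and $m$ is its degree on $E$. We always assume $\beta\ne0$ or $2g-2+n>0$, so that there is a map
$$\varphi:\M_{g,n}(\tX,\pi^!\beta-me)\longrightarrow M:=\M_{g,n}(X,\beta).$$
The basic question is when
\begin{equation}\label{Q}
\varphi_*[\M_{g,n}(\tX,\pi^!\beta)]^\vir=[\M_{g,n}(X,\beta)]^\vir \quad\text{in } A_*(M).
\end{equation}
Let $V$ be a vector bundle on $X$, let $\mathbf c$ be an invertible multiplicative characteristic class, and let $\alpha_i\in H^*(X)$. By the projection formula, \eqref{Q} implies the equality of twisted invariants
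\begin{equation}\label{Qnum}
\langle\pi^*\alpha_1,\dots,\pi^*\alpha_n\rangle^{\tX,\mathbf c,\pi^*V}_{g,n,\pi^!\beta}
=\langle\alpha_1,\dots,\alpha_n\rangle^{X,\mathbf c,V}_{g,n,\beta}.
\end{equation}

After work of Gathmann \cite{Ga} and Hu \cite{Hu}, Lai \cite{Lai} proved \eqref{Qnum} for $g=0$ in two cases: when $N$ is convex and has a globally generated subbundle of rank at least two, and when $Z$ has no rational curves. Lai also showed that the equality can fail, and left the correction term open. The genus zero hypothesis has since been weakened to the condition that $\det N$ has non-negative degree on rational curves. This was done by Chen and Du \cite{CD} for primary invariants, and by Lee and Yun \cite{LY} for \eqref{Q}.

Less is known in positive genus. For $Z$ a point and $\beta\neq0$, Hu proved the equality of primary invariants when $g\le1$ or $\dim X\le3$; see also \cite{HHKQ} for threefolds. Lee and Yun disproved Hu's conjecture that this extends to all genera and dimensions. Under positivity assumptions, they also compared the virtual class of $X$ with that of the \emph{pair} $(\tX,E)$, for $g\le1$ and for $\dim Z\ge4$. They left open the passage from the pair to $\tX$, because the normal bundle of $E$ is not positive.

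This paper treats every genus and every normal bundle. The answer is governed by the following number.

\begin{definition}
Let $f:C\to X$ be a stable map, and let $C'\subset C$ be a connected subcurve with $f(C')\subset Z$. Let $h$ be its arithmetic genus, $\gamma\in H_2(Z)$ its class, and $k$ the number of nodes joining it to the rest of $C$. The \emph{index} of $C'$ is
$$\eps(C')=\chi(C',f^*N)+k=c_1(N)\cdot\gamma+r(1-h)+k .$$
The pair $(h,\gamma)$, and the subcurve $C'$, are \emph{essential} if $[\M_{h,j}(Z,\gamma)]^\vir\ne0$ for some $j$.
\end{definition}

Let $M^{\le0}$ and $M^{<0}$ be the sets of maps in $M$ having an essential subcurve of index $\le0$ and $<0$ respectively. They are closed, being finite unions of images of gluing maps. A class is \emph{supported} on a closed set if it is pushed forward from that set.

\begin{theorem}\label{thm1}
For all $X,Z,g,n,\beta$, the difference of the two sides of \eqref{Q} is supported on $M^{\le0}$. In particular, \eqref{Q} and \eqref{Qnum} hold if all essential subcurves of maps in $M$ have positive index.
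\end{theorem}

The bound on the index is optimal in every genus and codimension (Example~\ref{sharp}). Under conditions on $(Z,N)$ alone, we find the difference exactly.

\begin{theorem}\label{thm2}
Suppose $c_1(N)\cdot\gamma\ge r(h-1)$ for every essential pair $(h,\gamma)$ with $h\le g$. Then
$$\varphi_*[\M_{g,n}(\tX,\pi^!\beta)]^\vir=[\M_{g,n}(X,\beta)]^\vir-(1-r)^g\sum_{\gamma}\iota_*[\M_{g,n}(Z,\gamma)]^\vir,$$
where $\gamma$ runs over the classes with $\iota_*\gamma=\beta$ and $c_1(N)\cdot\gamma=r(g-1)$. The hypothesis holds in each of these cases:
\begin{enumerate}
\item $g\le1$, and $\det N$ has non-negative degree on the curves in $Z$ of geometric genus at most $g$;
\item $g$ is arbitrary, $\dim Z\ge4$, and both $c_1(N)$ and $(\dim Z-3)\,c_1(N)+rK_Z$ are nef.
\end{enumerate}
\end{theorem}

For $g=0$ the sum vanishes in case 1, and we recover the genus zero theorems above. The condition $\dim Z\ge4$, which already appears in \cite{LY}, cannot be relaxed to $\dim Z\geq3$ (Example~\ref{three}).

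Both theorems come from a formula for the whole correction term. Its notation is set up in Section~\ref{prelim}. Briefly:
\begin{itemize}
\item $\Gamma$ is a bipartite graph. Its outer vertices stand for curves in $X$, and its inner vertices for curves in $Z$.
\item An inner vertex $v$ has a genus $h_v$, a number $k_v$ of edges, an index $\eps_v$, and a space $\M_v$ of stable maps to $Z$.
\item $M_\Gamma$ is the fibre product of the spaces at the vertices, and $\xi_\Gamma:M_\Gamma\to M$ is the gluing map.
\item The trivial graph has one outer vertex and no inner vertex. For it, $M_\Gamma=M$.
\end{itemize}

\begin{theorem}\label{thm3}
There are classes $\sD_{v,m}\in A^*(\M_v)[\psi_1,\dots,\psi_{k_v}]$, for $m\in\bZ$, which depend on $(Z,N)$ but not on $X$, with the following properties.
\begin{enumerate}
\item $\sD_{v,m}$ is homogeneous of degree $(r-1)m-\eps_v$. It vanishes if this number is negative.
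\item For all $g,n,\beta,m$,
\begin{equation}\label{main}
\varphi_*[\M_{g,n}(\tX,\pi^!\beta-me)]^\vir=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{\sum m_v=m}\xi_{\Gamma*}\Big(\prod_{v\text{ inner}}\sD_{v,m_v}\cap[M_\Gamma]^\vir\Big).
\end{equation}
Here the variables $\psi_t$ are the cotangent classes at the outer ends of the edges. The sum is finite.
\item If $\eps_v=0$, then $\sD_{v,0}=-(1-r)^{h_v}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Modulo classes supported on $M^{<0}$, we have
$$\varphi_*[\M_{g,n}(\tX,\pi^!\beta)]^\vir=\sum_{\Gamma:\ \text{all }\eps_v=0}\frac{\prod_v\big(-(1-r)^{h_v}\big)}{|\Aut\Gamma|}\,\xi_{\Gamma*}[M_\Gamma]^\vir,$$
and $\varphi_*[\M_{g,n}(\tX,\pi^!\beta+de)]^\vir=0$ for all $d>0$.
\end{corollary}

The remaining classes $\sD_{v,m}$ are determined by a finite recursion. We do not obtain a closed expression for them. At the level of numbers, it is known that the invariants of $\tX$ are determined by those of $X$ and $Z$ and topological data \cite{HLR,Fan}, and Iritani \cite{Ir} has decomposed the quantum cohomology of $\tX$. Theorem~\ref{thm3} is an identity of cycles on $M$. Its control of supports and degrees is what answers the question \eqref{Q}.

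As in \cite{Hu} and \cite{Lai}, we degenerate $X$ and $\tX$ to the normal cone. In Section~\ref{local} we show that the relative virtual classes of both local models push forward to operational classes on the spaces of stable maps to $Z$. This is a virtual push-forward property in the spirit of \cite{Ma2,Qu}. The proof uses the diagram from Behrend's product formula \cite{Be2}, and works over arbitrary families of curves with a bundle, as in \cite{BHPSS}. Operational classes of negative degree vanish, and this fact takes the place of convexity. In Section~\ref{formula} we eliminate the relative classes of $(\tX,E)$. The triangularity used there is that of \cite{MP,HLR}, and we apply it one inner vertex at a time. We then compute the multiplicity $-(1-r)^h$ on a bundle over a curve. Section~\ref{conseq} deduces the other statements and gives examples.

\section{Preliminaries and notation}\label{prelim}

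Chow groups have rational coefficients. For a Deligne--Mumford stack $B$, we write $A^*(B)$ for the operational Chow ring \cite[Chapter 17]{Fu}. We have $A^i(B)=0$ for $i<0$, since such a class sends the fundamental class of an integral $T\to B$ into $A_{\dim T-i}(T)=0$. A class in $A^0(B)$ is a locally constant function. If $p:B'\to B$ is proper, $p^!$ is a bivariant class for $p$, and $\alpha\in A^*(B')$, then $p_*(\alpha\cdot p^!)\in A^*(B)$. Virtual pull-backs are bivariant classes. They commute with one another, and they compose for compatible triples of obstruction theories \cite[Section 4]{Ma1}. All curve classes attached to vertices are effective or zero.

\begin{definition}
A \emph{type} $v$ consists of a genus $h_v$, a class $\gamma_v\in H_2(Z)$, a set of $k_v$ roots and a set of $n_v$ legs. It must be of one of two kinds.
\begin{enumerate}
\item \emph{Stable}: $\gamma_v\ne0$ or $2h_v-2+k_v+n_v>0$. We put
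$$\M_v=\M_{h_v,k_v+n_v}(Z,\gamma_v),\qquad \eps_v=c_1(N)\cdot\gamma_v+r(1-h_v)+k_v.$$
\item \emph{Unstable}: $h_v=0$, $\gamma_v=0$, and $(k_v,n_v)$ is $(1,0)$, $(1,1)$ or $(2,0)$. We put $\M_v=Z$ and $[\M_v]^\vir=[Z]$. The index $\eps_v$ is $r-1$, $r$ or $r+1$ respectively. The first of these types is called a \emph{leaf}.
\end{enumerate}
\end{definition}

Note that $\eps_v>0$ whenever $(h_v,\gamma_v)=(0,0)$. For both kinds,
\begin{equation}\label{dim}
\vdim\M_v+\eps_v=(c_1(Z)+c_1(N))\cdot\gamma_v+(\dim Z+r-3)(1-h_v)+n_v+2k_v .
\end{equation}

\begin{definition}
An \emph{admissible graph} for $(g,n,\beta)$ is a connected bipartite graph $\Gamma$ with $n$ labelled legs, such that:
\begin{enumerate}
\item each inner vertex $v$ carries a type, whose roots are the edges at $v$ and whose legs are the legs at $v$;
\item each outer vertex $w$ carries a genus $g_w$ and a class $\beta_w\in H_2(X)$, with $\beta_w\ne0$ unless $w$ is the only vertex;
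\item the classes add up to $\beta$ in $H_2(X)$, and the genera add up to $g-b_1(\Gamma)$.
\end{enumerate}
\end{definition}

For an outer vertex with $k_w$ edges and $n_w$ legs, put $\M_w=\M_{g_w,k_w+n_w}(X,\beta_w)$ and $\M^Z_w=\M_w\times_{X^{k_w}}Z^{k_w}$. The latter carries the Gysin pull-back $\iota^![\M_w]^\vir$. Let $M_\Gamma$ be the fibre product of all $\M_w^Z$ and $\M_v$, over one copy of $Z$ for each edge. Writing $\Delta$ for a product of diagonals of $Z$, set
$$[M_\Gamma]^\vir=\Delta^!\Big(\prod_w\iota^![\M_w]^\vir\times\prod_v[\M_v]^\vir\Big).$$
The map $\xi_\Gamma$ glues the curves and stabilizes, an unstable vertex being regarded as a contracted rational curve. Thus a leaf requires a marked point to lie on $Z$ and then forgets it.

\begin{lemma}\label{subcurve}
Suppose $[M_\Gamma]^\vir\ne0$, and let $v$ be a stable inner vertex. Then each map in the image of $\xi_\Gamma$ has an essential subcurve of index $\eps_v$.
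\end{lemma}

\begin{proof}
The neighbours of $v$ have non-zero class, so stabilization removes none of them entirely. The curve at $v$ therefore survives with exactly $k_v$ attaching nodes. It is essential because $[\M_v]^\vir\ne0$.
\end{proof}

We also need to glue inside $Z$. Let $S$ be a connected graph obtained from a collection of types by pairing some of their roots and legs. Suppose its total genus, total class, and unpaired roots and legs form a type $v$. Let $M_S$ be the fibre product over $Z$ of the spaces $\M_u$ at its vertices, with $[M_S]^\vir=\Delta^!\prod_u[\M_u]^\vir$. Gluing and stabilizing gives a proper map $\zeta_S:M_S\to\M_v$.

\begin{lemma}\label{glue}
There is a bivariant class $\zeta_S^!$ with $\zeta_S^![\M_v]^\vir=[M_S]^\vir$. If $v$ is stable and the stabilization of $S$ has an edge, then every class $\zeta_{S*}(\alpha\cdot\zeta_S^!)$ of degree zero vanishes.
\end{lemma}

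\begin{proof}
If $v$ is unstable, then $M_S$ is a product of $Z$ with spaces $\M_{0,j}$, and we use flat pull-back. Otherwise let $S'$ be the stabilization of $S$, and factor $\zeta_S$ as $M_S\to M_{S'}\to\M_v$. The first map is a composition of base changes of forgetful maps, so it is flat. The second is, on an open and closed substack, a base change of the gluing map of prestable curves. So it has a Gysin map, whose codimension is the number of edges of $S'$. Both pull-backs preserve virtual classes, by the axioms proved in \cite{Be1}. For the last claim, push forward to $M_{S'}$ first. The result is an operational class of negative degree.
\end{proof}

\section{Relative virtual classes of the local models}\label{local}

\subsection{Push-forward to the centre}

Let $Y=\bP(N\oplus\sO)$. Let $\tY$ be its blow-up along the zero section $Z$, with exceptional divisor $E_0$. Both contain $E=\bP(N)$ as the divisor at infinity. In this section $V$ denotes $Y$ or $\tY$.

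Fix a type $v$ and a contact order $d_t\ge1$ for each root $t$. Fix also $m\in\bZ$, with $m=0$ if $V=Y$. Let $K$ be the space of stable log maps \cite{Ch,GS} to $(V,E)$ with the following data: genus $h_v$, class $\gamma_v$ in $Z$, contact order $d_t$ at the root $t$ and zero at the legs, and degree $m$ on $E_0$ if $V=\tY$. There is a proper map $p:K\to\M_v$. On these curves $T_V(-\log E)$ has degree $(c_1(Z)+c_1(N))\cdot\gamma_v+r\sum d_t-(r-1)m$. Hence \eqref{dim} gives
\begin{equation}\label{dimK}
\vdim K-\vdim\M_v=\eps_v+\sum_t(rd_t-1)-(r-1)m .
\end{equation}

\begin{proposition}\label{key}
If $v$ is stable, there is a bivariant class $p^!$ with $p^![\M_v]^\vir=[K]^\vir$.
\end{proposition}

\begin{proof}
Put $h=h_v$ and $j=k_v+n_v$. Assume first that $(h,j)\ne(1,0)$. The stacks below then have affine stabilizers, so \cite{Kr} applies to their open substacks of finite type.

\textbf{Step 1.} Let $\fM$ be the stack of $j$-pointed prestable curves of genus $h$. Let $\fM'$ be the stack of maps $\rho:C\to\bar C$ between such curves which contract trees of rational components and are isomorphisms elsewhere. We call these maps contractions. We have $R\rho_*\sO_C=\sO_{\bar C}$, so a deformation of $C$ induces a unique deformation of $\rho$. Thus the source map $\fM'\to\fM$ is \'etale.

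Let $\fL$ be the stack of basic log maps to $\mathcal A=[\bA^1/\mathbb G_m]$ with the given genus and contact orders. It has pure dimension $\dim\fM$. The class $[K]^\vir$ is the virtual pull-back of $[\fL]$ for the obstruction theory given by the cohomology of $T_V(-\log E)$; see \cite{AW}. The same is then true with $\fL$ replaced by $\fL'=\fL\times_\fM\fM'$, formed using the source map. Let $\sigma:\fL'\to\fM$ record $\bar C$. Since $\fM$ is smooth,
$$\sigma^!\alpha=\Delta_\fM^!(\alpha\times[\fL'])$$
defines a bivariant class, and $\sigma^![\fM]=[\fL']$.

\textbf{Step 2.} Let $\bar C\to T$ be any family in $\fM$, and let $\mathcal N$ be a bundle of rank $r$ on $\bar C$. Build $\mathcal V\to\bar C$ from $\mathcal N$ as $V$ was built from $N$. Let $K_T$ be the space of stable log maps to the fibres of $\mathcal V/T$, with the given $d_t$ and $m$, whose projection to $\bar C$ is a contraction. The last condition says that the stabilized projection is the identity of $\bar C$. This is a closed condition, so $K_T$ is proper over $T$.

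The divisor at infinity defines a smooth representable map $\mathcal V\to\bar C\times\mathcal A$. Over $T\times_\fM\fL'$, the space $K_T$ is open in the space of lifts of $C\to\bar C\times\mathcal A$ to $\mathcal V$. Therefore
$$q:K_T\to T\times_\fM\fL'$$
has a perfect obstruction theory, given by the cohomology of $T_{\mathcal V/\bar C}(-\log E)$. Put $p_T^!=q^!\sigma^!$. This construction commutes with base change in $T$.

\textbf{Step 3.} Take $T=\M_v$, with $\mathcal N$ the pull-back of $N$. Then $K_T=K$. The map $s:\M_v\to\fM$ has the obstruction theory given by the cohomology of $T_Z$ on $\bar C$, which equals its cohomology on $C$. The sequence
$$0\to T_{V/Z}(-\log E)\to T_V(-\log E)\to T_Z\to0$$
of relative tangent bundles of $V\to Z\times\mathcal A\to\mathcal A$ gives a compatible triple for $K\to\M_v\times_\fM\fL'\to\fL'$. Hence
$$[K]^\vir=q^!s^![\fL']=q^!s^!\sigma^![\fM]=q^!\sigma^!s^![\fM]=p_T^![\M_v]^\vir .$$

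Finally let $(h,j)=(1,0)$, so that $\gamma_v\ne0$. Add one leg, obtaining $p_1:K_1\to\M_{1,1}(Z,\gamma_v)$. Let $\mu$ denote either forgetful map, and fix an ample divisor class $\omega$ on $Z$. By the divisor equation,
$$p^!=(\omega\cdot\gamma_v)^{-1}\,\mu_*\circ\ev^*\omega\circ p_1^!\circ\mu^*$$
has the required property.
\end{proof}

So for $\alpha\in A^*(K)$, the cycle $p_*(\alpha\cap[K]^\vir)$ is obtained by applying the operational class $p_*(\alpha\cdot p^!)$ to $[\M_v]^\vir$. We denote this operational class by $\langle\alpha\rangle_V$. If $v$ is unstable, then $\M_v=Z$ is smooth, and we define $\langle\alpha\rangle_V$ to be the class Poincar\'e dual to $p_*(\alpha\cap[K]^\vir)$.

Let $H=c_1(\sO_E(1))$ and $Q=N/\sO_E(-1)$. Given an integer $a_t\ge0$ for each root, define $d_t$ and $j_t$ by
$$a_t=r(d_t-1)+j_t,\qquad 0\le j_t\le r-1,$$
and put $|a|=\sum a_t$. Some legs may be declared \emph{special}, each special leg $s$ having an exponent $b_s\ge0$. Define classes in $A^*(\M_v)$ by
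$$\tA_{v,m}(a)=\Big\langle\prod_t\ev_t^*c_{r-1-j_t}(Q)\Big\rangle_{\tY},\qquad
\sA_v(a;b)=\Big\langle\prod_t\ev_t^*c_{r-1-j_t}(Q)\prod_{s}\psi_s^{b_s}\ev_s^*[Z]\Big\rangle_Y .$$
We write $\sA_v(a)$ if no leg is special. By \eqref{dimK},
\begin{equation}\label{degA}
\deg\tA_{v,m}(a)=(r-1)m-\eps_v-|a|,\qquad \deg\sA_v(a;b)=\sum_s(b_s+r)-\eps_v-|a| .
\end{equation}

\subsection{Classes of degree zero}

\begin{lemma}\label{universal}
If $\eps_v=0$, then $\sA_v(0)$ and $\tA_{v,0}(0)$ are rational numbers depending only on $r,h_v,k_v,n_v$.
\end{lemma}

\begin{proof}
Both classes have degree zero. Their value at a point $f:\bar C\to Z$ is the degree of $\prod_t\ev_t^*c_{r-1}(Q)\cap p_T^![T]$, where $T$ is the point $(\bar C,f^*N)$. By Step 2 above, this number is constant in connected families of pairs $(\bar C,\mathcal N)$. Here $\mathcal N$ has rank $r$ and degree $r(h_v-1)-k_v$. The stack of such pairs is connected, since it is smooth over $\fM$ and has irreducible fibres over smooth curves. In the case $(h,j)=(1,0)$, the number equals the one with a leg added.
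\end{proof}

For the unstable type with one root and one special leg, write $U(a,b)=\sA_v(a;b)$. It lies in $A^{b-a}(Z)$, so it vanishes for $b<a$. The non-vanishing of the diagonal entries is due to Hu, Li and Ruan \cite{HLR}. We include a proof.

\begin{lemma}\label{diagonal}
For $a=r(d-1)+j$ with $0\le j<r$, we have $U(a,a)=d^{-j-1}((d-1)!)^{-r}$. In particular $U(0,0)=1$.
\end{lemma}

\begin{proof}
We may restrict to a fibre $(\bP^r,\bP^{r-1})$. Its log tangent bundle is $\sO(1)^{\oplus r}$, so the genus zero space $K$ is log smooth, and its virtual class is its fundamental class. Let $K_0\subset K$ be the locus where the leg $x$ maps to the origin. Translations make $\ev_x$ a trivial fibration over $\bA^r$. So the polynomial maps $\sum_{i=1}^d c_iz^i$, with $c_i\in\mathbb C^r$ and $c_d\ne0$, taken up to scaling $z$, are dense in $K_0$.

For any $f\in K_0$, each connected component of $f^{-1}(\bP^{r-1})$ has positive total contact order, so it contains the root. By stability and the genus zero condition, the connected component of $f^{-1}(\bA^r)$ containing $x$ is then an affine line, on which $f$ is a non-constant polynomial of degree at most $d$. The coordinate $z$ centred at $x$ varies algebraically up to scale: contract the universal curve by $\sO(x)$ and place the root at infinity. The Taylor coefficients $c_1,\dots,c_d$ thus define a birational map from $K_0$ to the weighted projective stack $\bP(1^r,\dots,d^r)$. Under it, $\sO(1)$ pulls back to the cotangent line at $x$.

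On the fibre, $c_{r-1-j}(Q)=H^{r-1-j}$. Requiring the root to lie on a general $\bP^j$ cuts out a cycle which maps birationally onto $\bP(1^r,\dots,(d-1)^r,d^{\,j+1})$. The degree of this stack is the stated number.
\end{proof}

\section{The blow-up formula}\label{formula}

\subsection{Degeneration to the normal cone}

Let $w$ be an outer vertex whose edges carry integers $a_t\ge0$. Let $K_w$ be the space of stable log maps to $(\tX,E)$ of genus $g_w$ and class $\pi^!\beta_w-(\sum d_t)e$, with contact orders $d_t$. Define $\sP_w(a)\in A_*(\M_w^Z)$ as the push-forward of
$$\prod_t\big(d_t\,\ev_t^*H^{j_t}\big)\cap[K_w]^\vir .$$

\begin{definition}
A \emph{system} $\sB$ is a collection of classes
$$\sB_{v,m}(a)\in A^{(r-1)m-\eps_v-|a|}(\M_v),$$
one for each type $v$, integer $m$, and tuple $a$ of non-negative integers indexed by the roots of $v$. We require compatibility with relabelling of roots and legs.
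\end{definition}

By \eqref{degA}, $\tA$ is a system. For a system $\sB$ and fixed $g,n,\beta$, define two classes in $A_*(M)$:
\begin{align}
\mathcal P_m(\sB)&=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{a,\ \sum m_v=m}\xi_{\Gamma*}\Delta^!\Big(\prod_w\sP_w(a)\times\prod_v\sB_{v,m_v}(a)\cap[\M_v]^\vir\Big),\label{P}\\
\mathcal X_m(\sB)&=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{b,\ \sum m_v=m}\xi_{\Gamma*}\Big(\prod_t\psi_t^{b_t}\prod_v\sB_{v,m_v}(b)\cap[M_\Gamma]^\vir\Big).\label{X}
\end{align}
Here $\Gamma$ runs over admissible graphs, and $a,b$ run over functions from the edges to $\bZ_{\ge0}$.

These sums are finite. Indeed, $\beta$ bounds the number of outer vertices. Since $g$ and $n$ are fixed, there are then finitely many possible graphs once the leaves are removed. In a non-zero term we have $(r-1)m_v\ge\eps_v$ for all $v$. So the $m_v$ are bounded below, and $m_v\ge1$ at each leaf. As their sum is $m$, the $m_v$ and the number of leaves are bounded. The degrees then bound $a$ and $b$.

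\begin{proposition}\label{degeneration}
\mbox{}
\begin{enumerate}
\item We have $\varphi_*[\M_{g,n}(\tX,\pi^!\beta-me)]^\vir=\mathcal P_m(\tA)$.
\item Let $I$ be a set of special legs with exponents $b_s$. In $A_*(M\times_{X^I}Z^I)$ we have
$$\prod_{s\in I}\psi_s^{b_s}\cap\iota^![M]^\vir=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_a\xi_{\Gamma*}\Delta^!\Big(\prod_w\sP_w(a)\times\prod_v\sA_v(a;b)\cap[\M_v]^\vir\Big),$$
where $\Gamma$ runs over the admissible graphs with all special legs at inner vertices.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W=Bl_{Z\times0}(X\times\bA^1)$. Let $\mathcal Z\subset W$ be the strict transform of $Z\times\bA^1$, and let $\tilde W=Bl_{\mathcal Z}W$. The general fibres are $X$ and $\tX$. The special fibres are $\tX\cup_EY$ and $\tX\cup_E\tY$. Consider stable log maps to the fibres whose image in $X$ has class $\beta$. For $\tilde W$ we also require degree $m$ on the exceptional divisor over $\mathcal Z$, which meets the special fibre in $E_0$.

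The virtual classes of the fibres are Gysin restrictions of one class on the family \cite[Appendix A]{MR}. Push this class forward to $M\times\bA^1$. For the second statement, first cap with $\prod\psi_s^{b_s}$ and pull back along $\mathcal Z^I\subset W^I$, and push forward to $(M\times_{X^I}Z^I)\times\bA^1$. The restrictions to $1$ and $0$ agree, and the restriction to $1$ is the left side.

At $0$ we use the degeneration formula \cite{Li}, in the cycle form of \cite[Section 1]{KLR}. After forgetting log structures, it writes the virtual class as a sum over connected bipartite graphs with edge weights $d_t$. The term of a weighted graph is $\prod d_t/|\Aut|$ times the glued class $\Delta_E^!\prod[K]^\vir$. The product is over all vertices, and $\Delta_E$ is the product of the diagonals of $E$ over the edges.

A vertex in $\tX$ which has an edge must have $\beta_w\ne0$, since $-(\sum d_t)e$ is not effective. So the graphs are admissible. Since $\mathcal Z$ misses $\tX$ and meets $Y$ transversally in $Z$, a special leg lies at an inner vertex and receives the class $\ev_s^*[Z]$.

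Finally, factor each diagonal as $E\to E\times_ZE\to E\times E$. The second map is a base change of the diagonal of $Z$. The first is the zero locus of a regular section of $\sO(1)\boxtimes Q$, whose Euler class is $\sum_jH^j\boxtimes c_{r-1-j}(Q)$. The map to $M$ factors through $M_\Gamma$, and pushing forward gives both formulas.
\end{proof}

\subsection{Construction of the vertex classes}

We look for a system $\sD$ with $\mathcal X_m(\sD)=\mathcal P_m(\tA)$. The following graphs turn this into an equation that does not involve $X$.

\begin{definition}
A \emph{cluster} is a connected graph $S$ whose vertices are types, divided into $Y$-vertices and $D$-vertices, such that:
\begin{enumerate}
\item each edge pairs a root of a $D$-vertex with a leg of a $Y$-vertex, and that leg is called special;
\item all roots of $D$-vertices are paired;
\item each $Y$-vertex has a root or a non-zero class, unless it is the only vertex.
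\end{enumerate}
The type $v$ of $S$ is formed by the total genus and class, the roots of the $Y$-vertices, and the unpaired legs. The \emph{principal} cluster of type $v$ has one $D$-vertex, of type $v$. Each of its roots is joined to an unstable $Y$-vertex with one root and one special leg.
\end{definition}

For a system $\sD$, put
\begin{equation}\label{Phi}
\Phi(\sD)_{v,m}(a)=\sum_S\frac1{|\Aut S|}\sum_{b,\ \sum m_u=m}\zeta_{S*}\Big(\prod_y\sA_y(a;b)\prod_u\sD_{u,m_u}(b)\cdot\zeta_S^!\Big).
\end{equation}
Here $S$ runs over clusters of type $v$, and automorphisms fix the roots and legs of $v$. The products are over $Y$-vertices $y$ and $D$-vertices $u$, and $b$ assigns an exponent to each edge. Condition 3 bounds the number of $Y$-vertices, so the sum is finite by the argument given for \eqref{X}. Adding up \eqref{dim} and \eqref{degA} over the vertices shows that each term has degree $(r-1)m-\eps_v-|a|$. So $\Phi(\sD)$ is a system.

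\begin{lemma}\label{regroup}
For every system $\sD$ we have $\mathcal X_m(\sD)=\mathcal P_m(\Phi(\sD))$.
\end{lemma}

\begin{proof}
In \eqref{X}, apply Proposition~\ref{degeneration}(2) at each outer vertex, with its edges as the special legs. We obtain a sum over connected graphs with three kinds of vertices, carrying the classes $\sP$, $\sA$ and $\sD$. Call them $P$-, $Y$- and $D$-vertices. Each edge joins a $Y$-vertex to a vertex of another kind. Apart from graphs with one vertex, every $P$-vertex has non-zero class, and so does every $Y$-vertex with no $P$-neighbour.

Each such graph arises in exactly one way up to isomorphism, because the original outer vertices are the connected components left after deleting the $D$-vertices. Its weight is therefore the inverse of the order of its automorphism group.

Now delete the $P$-vertices instead. The connected components are clusters, and contracting them gives an admissible graph. Conversely, any choice of clusters for the inner vertices of an admissible graph occurs. Gysin maps commute with proper push-forward and with operational classes. So by Lemma~\ref{glue}, the sum over clusters at a vertex $v$ gives $\Phi(\sD)_{v,m_v}(a)\cap[\M_v]^\vir$. The result is \eqref{P}.
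\end{proof}

\begin{lemma}\label{solve}
There is a unique system $\sD$ with $\Phi(\sD)=\tA$.
\end{lemma}

\begin{proof}
Only pairs $(v,m)$ with $(r-1)m\ge\eps_v$ matter, since all other classes have negative degree. Order these pairs lexicographically by $(\omega\cdot\gamma_v,h_v,k_v,n_v,m)$, with $\omega$ ample on $Z$. This order is well founded.

Consider a non-zero term of \eqref{Phi} and one of its $D$-vertices $u$. We claim that $(u,m_u)<(v,m)$ unless $S$ is principal. We compare the five entries in turn.
\begin{itemize}
\item We have $\omega\cdot\gamma_u\le\omega\cdot\gamma_v$ and $h_u\le h_v$. If both are equalities, then $S$ is a tree, and all other vertices have genus zero and class zero.
\item In that case every $Y$-vertex has a root. The $k_u$ neighbours of $u$ are distinct, so $k_u\le k_v$. If equality holds, they are the only $Y$-vertices, and each has exactly one root.
\item We have $n_u\le n_v$. If equality holds here too, all other $D$-vertices are leaves.
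\item Each leaf has $m\ge1$. So either $m_u<m$, or there are no other $D$-vertices and $S$ is principal.
\end{itemize}
This proves the claim. The equation for $(v,m)$ therefore reads
$$\sum_b\sD_{v,m}(b)\prod_t\ev_t^*U(a_t,b_t)=\tA_{v,m}(a)-\big(\text{terms involving only earlier classes of }\sD\big).$$
Both sides vanish for $|a|>(r-1)m-\eps_v$. Also $U(a_t,b_t)=0$ for $b_t<a_t$, and $U(a_t,a_t)$ is a non-zero number by Lemma~\ref{diagonal}. So the equation determines $\sD_{v,m}(a)$ by descending induction on $|a|$. Compatibility with relabelling follows from uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}, parts 1 and 2]
Take $\sD$ from Lemma~\ref{solve}, and put $\sD_{v,m}=\sum_b\sD_{v,m}(b)\prod_t\psi_t^{b_t}$. The construction uses only $Z$ and $N$, and the degree is as stated. The right side of \eqref{main} is $\mathcal X_m(\sD)$. By Lemma~\ref{regroup} this equals $\mathcal P_m(\tA)$, which is the left side by Proposition~\ref{degeneration}(1).
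\end{proof}

\begin{lemma}\label{terms}
Consider a non-zero term of \eqref{main} with $m\le0$. Either it is supported on $M^{<0}$, or $m=0$ and $\eps_v=m_v=0$ at every inner vertex.
\end{lemma}

\begin{proof}
If some $\eps_v<0$, then $v$ is stable and Lemma~\ref{subcurve} applies. Otherwise $0\le\eps_v\le(r-1)m_v$ for all $v$, while $\sum m_v=m\le0$.
\end{proof}

\subsection{Vertices of index zero}

\begin{lemma}\label{constant}
If $\eps_v=0$, then $\sD_{v,0}=\tA_{v,0}(0)-\sA_v(0)$. In particular it is a number depending only on $r,h_v,k_v,n_v$.
\end{lemma}

\begin{proof}
The class $\Phi(\sD)_{v,0}(0)$ has degree zero. By Lemma~\ref{glue}, a cluster $S$ contributes only if its stabilization has no edge. Since $(h_v,\gamma_v)\ne(0,0)$, such an $S$ is a tree in which one vertex $u_0$ carries all of the genus and class. Moreover, each branch at $u_0$ contains at most one root or leg of $v$. Any $D$-vertex $u\ne u_0$ has $\eps_u>0$, hence $m_u>0$.

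If $u_0$ is a $Y$-vertex, then $\sum m_u=0$ leaves no $D$-vertex, and the contribution is $\sA_v(0)$. If $u_0$ is a $D$-vertex, each branch contains a $Y$-vertex, hence exactly one root. Then $\eps_{u_0}=\eps_v=0$ and $m_{u_0}\ge0$. So there is no other $D$-vertex, $S$ is principal, and the contribution is $\sD_{v,0}$. Thus $\tA_{v,0}(0)=\sA_v(0)+\sD_{v,0}$. Now apply Lemma~\ref{universal}.
\end{proof}

It remains to find this number in one example. Fix $h,k,n'\ge0$, and let $Z$ be a smooth curve of genus $h$. Take
$$N=L\oplus\sO^{\oplus(r-1)},\qquad\deg L=r(h-1)-k,\qquad X=\bP(N\oplus\sO),\qquad\beta=[Z]+k\ell,$$
where $\ell$ is a line in a fibre. Let $I$ be the genus $h$ invariant of $X$ in class $\beta$, with $k$ insertions of a point and $n'$ insertions of a fibre. Let $\tilde I$ be the corresponding invariant of $\tX$ in class $\pi^!\beta$.

\begin{lemma}\label{test}
We have $\tilde I-I=\sD_{v,0}$, where $v$ has genus $h$, class $[Z]$, $k$ roots and $n'$ legs.
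\end{lemma}

\begin{proof}
Represent the insertions by points $x_i\notin Z$ and by fibres, lying over $k+n'$ distinct points of the base. A stable map of genus $h$ and class $\beta$ consists of a section together with rational trees in fibres. A subcurve of index $\le0$ must therefore contain the section, which must be $Z$. If such a map meets the constraints, it is the union of $Z$ with the $k$ lines joining $Z$ to the $x_i$. Its only subcurve in $Z$ has index zero.

So the constraints miss $M^{<0}$. By Lemma~\ref{terms}, only one non-trivial graph contributes. It has the inner vertex $v$, joined to $k$ outer vertices of class $\ell$ with one leg each, and it has no automorphisms. Near the map just described, $M_\Gamma$ is smooth of the expected dimension, and evaluation identifies it with an open subset of $X^k\times Z^{n'}$. The contribution is therefore $\sD_{v,0}$.
\end{proof}

\begin{lemma}\label{values}
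We have $I=(r+1)^h$ and $\tilde I=(r+1)^h-(1-r)^h$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Both $X$ and $\tX$ are bundles over $Z$, with fibre $F=\bP^r$ or $F=Bl_0\bP^r$. They are associated with $L$ and the $\mathbb C^*$-action on the first coordinate. Let $D_1\subset F$ be the toric divisor where this coordinate vanishes. A point of $D_1$ defines a constant section, whose class $\sigma_0$ is $[Z]$ or $\pi^![Z]$.

Let $\sE=\sum T_i*T^i$ be the Euler class of the small quantum ring of $F$, where $T_i,T^i$ are dual bases. Let $\mathsf S$ be the Seidel element \cite{Se}. It is the generating series of one-point section invariants of the bundle over $\bP^1$ with $\deg L=-1$, with classes measured from $\sigma_0$. For classes $\alpha_i\in H^*(F)$ placed on distinct fibres, we have
\begin{equation}\label{tqft}
\sum_{\delta\in H_2(F)}q^\delta\langle\alpha_1,\dots,\alpha_n\rangle_{h,\sigma_0+\delta}=\int_F\sE^h*\mathsf S^{-\deg L}*\alpha_1*\dots*\alpha_n .
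\end{equation}
This is the standard gluing rule for section invariants, and it can be seen as follows. Proposition~\ref{key} holds for absolute stable maps, with $\fM$ in place of $\fL$. The invariants are the degrees of $\prod\ev_i^*\alpha_i\cap p_T^![T]$, where $T$ is the point given by the pointed base curve and $L$. So they are unchanged when these data are deformed. Degenerate to a curve with rational components, on which $L$ is trivial except on tails of degree $\pm1$. On $\fM'$, the smoothing parameter of a node of $\bar C$ is the product of the parameters of the nodes above it. As in the proof of the splitting axiom \cite{Be1}, each node may then be replaced by the diagonal class of $F$. A handle gives $\sE$, and a tail of degree $-1$ gives $\mathsf S$. A tail of degree $1$ gives $\mathsf S^{-1}$, since two opposite tails deform away. This proves \eqref{tqft}.

For a toric Fano manifold $F$, one has $\mathsf S=[D_1]$ by \cite{MT}.

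\textbf{Step 2.} For $F=\bP^r$ the quantum ring is $\bQ[q][y]/(y^{r+1}-q)$. We have $\mathsf S=y$, $\sE=(r+1)y^r$ and $\pt=q/y$. The right side of \eqref{tqft} is $q^k(r+1)^h\int y^r$. Hence $I=(r+1)^h$.

\textbf{Step 3.} For $F=Bl_0\bP^r$, let $y$ be the hyperplane class and $x=[D_1]$. By Batyrev's presentation, proved in \cite{Gi}, the quantum ring is
$$\bQ[q_1,q_2][x,y]\big/\big(x^r-q_1(y-x),\ y(y-x)-q_2\big).$$
Here $q_1=q^e$ and $q_2=q^{\ell-e}$ have degrees $r-1$ and $2$. The Jacobian of the two relations is
$$J=x^{r-1}\big(2ry-(r-1)x\big).$$
The Grothendieck residue and $\int_F$ are both $\bQ[q_1,q_2]$-linear of degree $-r$, hence proportional. Both take the value $2r$ on $J$, so they are equal. The residue of $Ju$ and the integral of $\sE*u$ both equal the trace of multiplication by $u$. Therefore $\sE=J$.

Next, $x*\pt=q_1q_2$. Indeed, a contributing class has non-zero degree on $x$, passes through a general point, and has Chern number at most $r+1$. So it is $\ell$, and one line passes through two points. By \eqref{tqft}, $\tilde I$ is the constant term of
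$$\int_Fx^r(\sE/x^r)^h .$$
For $h=0$ this is $\int_Fx^r=0$, as required. For $h\ge1$ it is $\Tr\big((\sE/x^r)^{h-1}\big)$. After inverting $q_1$ we may eliminate $y=x+x^r/q_1$, which gives
$$x^{r+1}(x^{r-1}+q_1)=q_1^2q_2,\qquad\sE/x^r=r+1+2r\,x^{r-1}/q_1 .$$
So the trace is polynomial in $q_2$. At $q_2=0$, the root $x=0$ has multiplicity $r+1$, and the other $r-1$ roots satisfy $x^{r-1}=-q_1$. The trace there is
$$(r+1)^h+(r-1)(1-r)^{h-1}=(r+1)^h-(1-r)^h .\qedhere$$
\end{proof}

Lemmas~\ref{constant}, \ref{test} and \ref{values} prove part 3 of Theorem~\ref{thm3}.

\section{Comparison with the virtual class of the base}\label{conseq}

\subsection{Proofs of the remaining statements}

\begin{proof}[Proof of Corollary~\ref{cor} and Theorem~\ref{thm1}]
The corollary follows from Lemma~\ref{terms} and part 3 of Theorem~\ref{thm3}. In its first formula, the trivial graph contributes $[M]^\vir$. Every other graph has an inner vertex of index zero, which is stable. By Lemma~\ref{subcurve}, its term is supported on $M^{\le0}$.
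\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By hypothesis, an essential subcurve attached at $k$ nodes has index at least $k$. So $M^{<0}$ is empty. In a non-zero term of Corollary~\ref{cor}, an inner vertex has no edges, and is therefore the whole graph. This gives the formula.

In case 1, an essential pair with $h\le g$ is represented by a stable map whose components have geometric genus at most $g$. Hence $c_1(N)\cdot\gamma\ge0\ge r(h-1)$.

In case 2, the same inequalities hold for $h\le1$. For $h\ge2$, the virtual classes with markings are pulled back from $\M_{h,0}(Z,\gamma)$. For an essential pair this space has non-negative virtual dimension, that is, $c_1(Z)\cdot\gamma\ge(\dim Z-3)(h-1)$. Therefore
$$(\dim Z-3)\,c_1(N)\cdot\gamma\ge r\,c_1(Z)\cdot\gamma\ge r(\dim Z-3)(h-1).\qedhere$$
\end{proof}

\subsection{Examples and remarks}

\begin{example}\label{sharp}
Take the manifold of Lemma~\ref{test} with $k=0$. Every subcurve has index $\ge0$, and the two primary invariants differ by $-(1-r)^h\ne0$. So in Theorem~\ref{thm1}, positive index cannot be weakened to non-negative index, for any genus or codimension. The cases $k>0$ show that subcurves of index zero contribute for every number of attaching nodes.
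\end{example}

\begin{example}
Let $Z$ be a projective space, $N=\sO^{\oplus2}\oplus\sO(-2)^{\oplus2}$ and $X=\bP(N\oplus\sO)$. Let $g=0$, and let $\beta$ be the class of a line in $Z$. Such a line has $\chi(N)=0$, so Corollary~\ref{cor} gives the correction $-\iota_*[\M_{0,n}(Z,\beta)]^\vir$. This agrees with Lai's computation by obstruction bundles \cite{Lai}.

For $g=1$ and $\beta=0$, and any $Z$, the correction is $(r-1)\,\iota_*[\M_{1,n}(Z,0)]^\vir$. This agrees with the identity of Chern classes $\pi_*c(\tX)=c(X)+(r-1)\,\iota_*c(Z)$.
\end{example}

\begin{example}
By adjunction, the second class in case 2 of Theorem~\ref{thm2} equals $(\dim X-3)\,c_1(N)+rK_X|_Z$. If both classes are ample, the proof gives $c_1(N)\cdot\gamma>r(h-1)$ for essential pairs with $\gamma\neq0$. Then \eqref{Q} holds for every $g$ and every $\beta\ne0$. This applies in any $X$ to complete intersections of sufficiently ample divisors with $\dim Z\ge4$. In $\bP^d$ with $d\ge8$, it is enough that the divisors have degree at least two.
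\end{example}

\begin{example}
Let $Z$ be holomorphic symplectic of positive dimension, for instance a K3 surface. For $\gamma\ne0$ the obstruction sheaf has a trivial quotient, so the virtual class vanishes \cite{KL}. It also vanishes for $\gamma=0$ and $h\ge2$. This follows from the virtual dimension if $\dim Z\ge4$, and from Mumford's relation and $c_1(Z)=0$ if $\dim Z=2$. So by Theorem~\ref{thm2}, \eqref{Q} holds for every $g$, every $\beta\ne0$ and every normal bundle.
\end{example}

\begin{example}\label{three}
Let $Z$ be a product of three curves of genus at least three, and let $B=\bP^1\times\bP^1$. Embed $Z$ as $\pt\times Z$ in $X=B\times Z$, so that $\tX=\tilde B\times Z$. The normal bundle is trivial and $K_Z$ is ample. Take $g=2$ and $n=0$, and let $\beta$ be a ruling of $B$.

The factor $Z$ contributes the obstruction class $\frac12(c_3-c_1c_2)(Z)\,\lambda_1^3$, and $\int_{\M_2}\lambda_1^3=1/2880$; see \cite{GP}. By the splitting axioms, the degree over $\M_2$ of the virtual class of the surface is the coefficient of $q^\beta$ in $\int\sE*\sE=\int\sE\cup\sE$. For $B$ we have $\sE=4\,\pt$, and this coefficient is $0$. For $\tilde B$ we have $\sE=5\,\pt-\sum q^\delta\delta$, summed over the three $(-1)$-curves, and the coefficient is $2\,e\cdot(\beta-e)=2$. Hence
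$$\langle\ \rangle^X_{2,0,\beta}=0,\qquad\langle\ \rangle^{\tX}_{2,0,\pi^!\beta}=\frac1{2880}\int_Z(c_3-c_1c_2)\ne0 .$$
Since $\beta$ does not come from $Z$, the formula of Theorem~\ref{thm2} fails here. The cause is a contracted subcurve of genus two attached at one node. It is essential and has index $-1$.
\end{example}

\begin{remark}
A disconnected centre can be blown up one component at a time. The hypothesis of Theorem~\ref{thm2} involves only a component and its normal bundle, so it persists at each step.
\end{remark}

\end{document}
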